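# Directional transience implies ballisticity for diffusions in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniformly elliptic diffusion in $\mathbb R^d$, $d\ge2$, whose coefficients are stationary with a finite range of dependence. We prove that if it escapes in some direction with positive probability, then it satisfies Sznitman's condition $(T')$. The directional zero–one law and the strong law of large numbers follow in every dimension $d\geq 2$. Moreover, every directionally transient diffusion of this class is ballistic and satisfies a central limit theorem.

## 1. Introduction

We use the model of Goergen [G1]. The generator is
$$\tfrac12\sum_{i,j} \mathsf a_{ij}(x,\omega)\partial^2_{ij}+\sum_i \mathsf b_i(x,\omega)\partial_i .$$
Under the environment law $\mathbb P$, the coefficients are stationary, and they are bounded, Lipschitz and elliptic with deterministic constants. Their restrictions to two sets at distance at least $R$ are independent. Write $P_{x,\omega}$ for the quenched law, $P_0=\mathbb E P_{0,\omega}$ for the annealed law, and $A_\ell=\{X_t\cdot\ell\to+\infty\}$.

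Condition $(T')|\ell$ says that for every $\gamma\in(0,1)$, all unit vectors $\ell'$ near $\ell$ and all $b>0$,
$$\limsup_{L\to\infty}L^{-\gamma}\log P_0(X\cdot \ell'\text{ reaches }-bL\text{ before }L)<0 .$$
Condition $(T)|\ell$ is the same statement with $\gamma=1$.

**Theorem A.** *Let $d\ge2$ and $\ell\in S^{d-1}$. If $P_0(A_\ell)>0$, then $(T')|\ell$ holds.*

**Corollary B.** *Let $d\ge 2$. There is a deterministic $v\in\mathbb R^d$ such that:*

1. *$X_t/t\to v$, $P_0$-almost surely.*
2. *For every $\ell$, $P_0(A_\ell)=1$ if $v\cdot\ell>0$, and $P_0(A_\ell)=0$ otherwise.*
3. *If $v\ne0$, then under $P_0$ the process $s^{-1/2}(X_{st}-stv)_{t\ge0}$ converges in law, as $s\to\infty$, to a Brownian motion.*

The method also gives a lattice result.

**Theorem C.** *For a nearest-neighbour walk in an i.i.d. uniformly elliptic environment on $\mathbb Z^d$, $d\ge2$, the assumption $P_0(A_\ell)>0$ implies $(T)|\ell$.*

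### Previous results

For diffusions, Goergen [G1] proved that the limiting velocity takes at most two values. He proved the zero–one law and the law of large numbers for $d=2$, following Zerner and Merkl [ZM], and left both open for $d\ge3$. Ballisticity and the central limit theorem were known under quantitative hypotheses such as $(T')$ [Sh, Sc, G2]. To my knowledge they were not known to follow from transience, even for $d=2$.

On the lattice, recent preprints of OpenAI prove the zero–one law for i.i.d. environments [O1] and for finite-range-dependent environments [O2]. A third proves that transience implies ballisticity in i.i.d. uniformly elliptic environments [O3]. Condition $(T)$ was known to follow from polynomial exit estimates [BDR, GR].

Theorem A resolves the two open problems of [G1], and it derives ballisticity from transience in a dependent environment. Theorem C strengthens the conclusion stated in [O3], although it could also be deduced from the main estimate of [O3] and our Section 7. The proof of Theorem A uses no result of [O1–O3].

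### Method and credit

Let $q_L$ be the quenched probability of advancing a distance $L$ without backtracking. The central estimate of [O3] is that $q_L<L^{-\beta}$ has superpolynomially small probability. From [O3] we take:

- the focus on $q_L$;
- the restart argument in Lemma 2;
- the use of tilted records in Lemma 9;
- the idea of using narrow tubes and separated endpoints in a multiscale construction.

The separation argument in Lemma 4 goes back to [ZM] and [G1, Lemma 4.1].

The main new observation is that a weaker estimate suffices. We bound only the ratio $q_L/q_{L^\varepsilon}$ (Proposition 8), which involves large scales alone. Points at which $q_{L^\varepsilon}$ is small are then shown not to percolate. This avoids the entropy and stationary-profile arguments of [O3]. Our construction of tubes needs neither joint regeneration times nor Gaussian limits. It uses only $P_0(A_\ell)>0$, so the zero–one law comes out as a consequence.

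### Results used

We use Harnack's inequality and the support theorem, with constants uniform in $\omega$, as in [G1]. We also use the following.

**(F1)** [G1, Lemma 3.2, (2.41), (3.39)–(3.40)]. If $P_0(A_\ell)>0$, then with positive probability $X\cdot\ell$ never reaches $-R$. On that event, almost surely, $A_\ell$ occurs and $X_t\cdot\ell/\max_{s\le t}X_s\cdot\ell\to1$.

**(F2)** [G1, Corollary 2.6]. If $P_0(A_\ell\cup A_{-\ell})=0$, then $X_t\cdot\ell/t\to0$ almost surely.

**(F3)** [G2, Theorem 2.6]. Let $B=(-L+R+2,L+2)\times(-\tilde L,\tilde L)^{d-1}$. Let $p_B$ be the quenched probability, starting from $0$, of leaving $B$ through the face $x_1=L+2$, and let $\rho_B=(1-p_B)/p_B$. There is a constant $C$ such that $(T')|e_1$ holds if
$$C\,\tilde L^{d-1}L^{3(d-1)+1}\,\mathbb E\rho_B^{s}<1$$
for some $s\in(0,1]$, $L\ge C$ and $R+2\le\tilde L<L^3$.

**(F4)** [Sc, Theorem 4.5]. For $d\ge2$, $(T')|\ell$ implies the law of large numbers with a deterministic velocity satisfying $v\cdot\ell>0$, and the annealed functional central limit theorem.

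*Proof of Corollary B from Theorem A.* If $P_0(A_\ell)=0$ for every $\ell$, apply (F2) to a basis and take $v=0$. Otherwise (F4) gives assertions 1 and 3, with $v\cdot\ell>0$ whenever $P_0(A_\ell)>0$. Conversely, $v\cdot\ell>0$ implies $P_0(A_\ell)=1$. ∎

## 2. Walkers and their lateral scale

From now on $P_0(A_\ell)>0$. After a rotation and a dilation, $\ell=e_1$ and $R=1/4$. Constants $c,C$ may depend on the law of the environment.

For $a\in\mathbb Z$, *level $a$* is the hyperplane $\Pi_a=\{x_1=a\}$, and $\mathcal F_a$ is generated by the coefficients on $\{x_1\le a\}$. Put $y(x)=x_2$. The *gap* between two points is $|y(x)-y(x')|$.

By Harnack's inequality, there is $\kappa_0\in(0,1)$ such that $f(z)\ge\kappa_0f(z+e_1/2)$ for every nonnegative harmonic function $f$ on $\{z_1-\frac14<x_1<z_1+1\}$.

A **walker** from $z\in\Pi_a$ dies at once with probability $1-\kappa_0$. Otherwise it follows the diffusion started at $z+e_1/2$, and dies on hitting $\{x_1=a+\frac14\}$. It is *alive at level $a+h$* if it reaches that level before dying, and we then write $\gamma_h$ for its first position there. By convention it is alive at level $a$, with $\gamma_0=z$.

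Let $K_z^h$ be the quenched sub-probability law of $\gamma=(\gamma_0,\dots,\gamma_h)$. Let $q_h(z)$ be its total mass and $q(z)=\lim_h q_h(z)$. Put
$$Y_i=y(\gamma_i)-y(\gamma_0),\qquad |\gamma|_u=\max_{i\le h}|Y_i-ui|\quad(u\in\mathbb R).$$

Different walkers are conditionally independent given $\omega$. We write $P$ for annealed probability. **An event involving $Y_i$ always includes the requirement that the walker is alive at that level.**

The kernels have four basic properties.

**(P1) Freshness.** $K_z^h$ is $\mathcal F_{a+h}$-measurable. The family of all kernels starting from level $a$ is independent of $\mathcal F_a$, and its law is translation invariant. By partitioning, the same holds at stopping levels. We may also condition on the positions of walkers at levels up to $a$, since their quenched law is $\mathcal F_a$-measurable.

**(P2) Restart.** Given $\omega$ and the past of a walker alive at $\gamma_b$, the law of its next $h$ positions dominates $K^h_{\gamma_b}$.

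For $b\ge1$, this follows from the strong Markov property and the definition of $\kappa_0$. Indeed, the probability that those positions lie in a given set is a nonnegative harmonic function of the starting point.

**(P3) One step.** There is $\kappa>0$ such that $K^1_z(\frac12\le\pm Y_1\le1)\ge\kappa$ for each sign and every $\omega$. This follows from the support theorem, even with the trajectory confined to distance $3$ from $z$.

**(P4) Survival and mixing.** By (F1), $p:=\mathbb Eq(0)>0$. Also $\mathbb E(q_h(0)-q(0))\to0$. If the mutual distances of $z^1,\dots,z^k$ tend to infinity, then $(q(z^i))_i$ converges in law to independent copies of $q(0)$. To see this, approximate $q(0)$ in $L^1$ by functions of the coefficients in a bounded set.

We often use the following **trial principle**. Suppose that in each of $N$ consecutive blocks of levels, some event occurs with conditional probability at least $\varepsilon$ whenever the walkers are alive at the start of the block. Then the probability of surviving all the blocks with no occurrence is at most $(1-\varepsilon)^N$. The conditional lower bounds always come from (P1) and (P2).

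Fix $\eta_0=\min(p^2/4,\kappa/2)$ and define
$$\sigma(h)=\inf\{r>0:\ \exists u\ \ \forall a\le h,\ \ P(|Y_a-ua|>r)\le\eta_0\}.$$
This function is finite and nondecreasing, and $\sigma(1)\ge1/2$ by (P3). By definition,
$$\text{for all }h\text{ and }u\text{ there is }a\le h\text{ with }P(|Y_a-ua|>\sigma(h)/2)>\eta_0. \tag{1}$$

**Lemma 1.** *There are slopes $v_h$, an integer $\Lambda\ge2$ and constants $c,C$ such that for all $h\ge1$:*

*(a) $\mathbb E K_0^h(|\gamma|_{v_h}\le4\sigma(h))\ge p/2$, and $|v_h|\le C\sigma(h)$.*

*(b) $P(\exists i\le a:|Y_i-v_hi|>8\sigma(h))\le Ca/h$ for $a\le h$.*

*(c) $\sigma(\Lambda h)\ge2\sigma(h)$.*

*(d) Two walkers in independent environments satisfy $|Y_h-Y'_h|>c\sigma(h)$ with probability at least $c$.*

*Proof.* Write $\sigma=\sigma(h)$.

(a) Choose $v_h$ as in the definition of $\sigma$, with $r=2\sigma$. Restart at the first level $i\le h$ at which $|Y_i-v_hi|>4\sigma$. With conditional probability at least $p-\eta_0$, the walker then has $|Y_h-v_hh|>2\sigma$. So such a level exists with probability at most $\eta_0/(p-\eta_0)\le p/2$. This proves the first claim. The second follows from the first, since $Y_1$ has a fixed law.

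(b) Call the probability $\varepsilon$. On the event in (a), no block of length $a$ contains such a deviation. The trial principle gives $p/2\le(1-\varepsilon)^{\lfloor h/a\rfloor}$.

(c) Apply (1) with $u=v_{\Lambda h}$. A deviation of one particular sign has probability at least $\eta_0/2$. Restarting $32$ times gives a deviation larger than $16\sigma(h)$, within $32h$ levels, with probability at least $(\eta_0/2)^{32}$. If $\sigma(\Lambda h)<2\sigma(h)$, this contradicts (b) for large $\Lambda$.

(d) Suppose the assertion fails with a small $\varepsilon$ in place of $c$. Then there is $m(h)$ with $P(|Y_h-m(h)|>\varepsilon\sigma)\le\varepsilon/p$. By (P1) and (P2), the law of $Y_{a+b}$ dominates the convolution of the laws of $Y_a$ and $Y_b$. Taking $a+b=h$, we find numbers $m(a)$ with
$$P(|Y_a-m(a)|>\varepsilon\sigma)\le\varepsilon/p^2\qquad(a\le h).$$
The same domination then gives $|m(a+b)-m(a)-m(b)|\le\delta:=3\varepsilon\sigma$ whenever $a+b\le h$.

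Put $f(a)=m(a)-am(h)/h$ and $F=\max|f|$. Since $|f(a)+f(h-a)|\le\delta$, some $a\le h/2$ has $|f(a)|\ge F-\delta$. Hence $F\ge|f(2a)|\ge2F-3\delta$, so $F\le9\varepsilon\sigma$. If $\varepsilon/p^2\le\eta_0$, the definition of $\sigma$ gives $\sigma\le10\varepsilon\sigma$. This is false for small $\varepsilon$. ∎

## 3. Moves

For $z$ on a level, define
$$W_h(z)=\int e^{-|\gamma|_{v_h}/\sigma(h)}\,K^h_z(d\gamma).$$

**Lemma 2.** *There are $C$ and $\alpha\in(0,1)$ such that, for all $h$ and $t\ge0$,*
$$\mathbb P(W_h(0)<e^{-t})\le Ce^{-\alpha t},\qquad \mathbb P(q(0)<e^{-t})\le Ce^{-\alpha t}.$$

*Proof.* We construct stopping levels $0=\tau_0<\tau_1<\cdots$ and $\mathcal F_{\tau_i}$-measurable measures $\nu_i\le K_0^{\tau_i}$, starting from the unit mass at $0$.

Given $\nu_i$ with $\tau_i<h$, extend its paths by a restart. Require the new piece to stay within $4\sigma(h)$ of the line of slope $v_h$ through its starting point. Let $m(a)$ be the fraction of the mass that reaches level $a$ in this way. By Lemma 1(a), $\mathbb E[m(h)\mid\mathcal F_{\tau_i}]\ge p/2$. So $m(h)\ge p/4$ with conditional probability at least $p/4$, and in that case the construction ends at level $h$.

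Otherwise let $\tau_{i+1}$ be the first level at which $m<p/4$. Define $\nu_{i+1}$ by using the extension up to level $\tau_{i+1}-1$, followed by one step as in (P3).

The number $N$ of rounds satisfies $\mathbb P(N>i)\le(1-p/4)^i$. Each round retains a fraction at least $\kappa p/4$ of the mass and adds at most $C\sigma(h)$ to the deviation. Thus $W_h(0)\ge e^{-CN}$.

For $q(0)$, use the same argument with $h=\infty$ and no lateral constraint. ∎

In particular $q>0$ almost surely, and
$$\pi:=\inf_{z,z'\in\Pi_0}\mathbb E[q(z)q(z')]>0.$$

A **plain move** of height $h$ from $z$ is a sample from the probability measure
$$Q^h_z(d\gamma)=W_h(z)^{-1}e^{-|\gamma|_{v_h}/\sigma(h)}K^h_z(d\gamma).$$
We have
$$e^{-|\gamma|_{v_h}/\sigma(h)}K_z^h\le Q^h_z\le W_h(z)^{-1}K^h_z,
\qquad \mathbb EQ_z^h(|\gamma|_{v_h}>t\sigma(h))\le Ce^{-ct}. \tag{2}$$
The last bound follows by splitting according to whether $W_h(z)\ge e^{-t/2}$.

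A **right move** draws two plain moves and keeps the one with the larger $Y_h$. A **left move** keeps the other one. Their laws are at most $2Q_z^h$.

Let $m_h$ be the annealed mean of $Y_h$ for a plain move, so that $|m_h-v_hh|\le C\sigma(h)$. Right and left moves have annealed means $m_h\pm s(h)\sigma(h)$, where
$$s(h)=\frac1{2\sigma(h)}\,\mathbb E\iint|Y_h-Y_h'|\,dQ_0^h\,dQ_0^h .$$

A **route** is a concatenation of moves, the type of each being chosen from the preceding path. By (P1), each move has its annealed law conditionally on the past.

**Lemma 3.** *For all $N$ and $\varepsilon>0$ there is $G$, independent of the heights, with the following property. The quenched law of a route with at most $N$ moves is bounded by $G$ times the law of a walker, plus a measure whose expected mass is at most $\varepsilon$.*

*Proof.* Outside probability $NC\delta^\alpha$, all the normalizing constants $W$ met by the route are at least $\delta$. Apply (2) and (P2), with $G=(2/\delta)^N$. ∎

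The same proof applies if a piece of a walker precedes the route, or if the last move is cut short. In particular, if two routes of boundedly many moves achieve some event with probability bounded below, then so do two walkers. The same is true for a route together with a walker.

## 4. Two walkers separate

We first show that distant walkers cannot move rigidly together.

**Lemma 4.** *There is $c>0$ such that, for all large $h$, two walkers started on $\Pi_0$ with gap at least $\sigma(h)/2$ satisfy $P(|Y_h-Y'_h|\ge c\sigma(h))\ge c$.*

*Proof.* Suppose not. Then there are $h\to\infty$ and starting points $z,z'$ with $y(z')-y(z)\ge\sigma/2$, where $\sigma=\sigma(h)$, such that $Y_h-Y_h'=o(\sigma)$ in probability on joint survival. By Lemma 1(c), $\sigma\to\infty$.

Let $F(\omega)$ be a median of $Y_h'$ under $K_{z'}^h/q_h(z')$. The variables $q(z)$ and $q(z')$ are positive and have a fixed law. It follows that $Y_h-F=o(\sigma)$, and then that $Y_h'-F=o(\sigma)$, in probability on survival. Put $y_*=F+(y(z)+y(z'))/2$. Outside probability $o(1)$, the first walker, if it survives, ends in $\{y\le y_*-\sigma/8\}$. Likewise the second ends in $\{y\ge y_*+\sigma/8\}$.

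We claim that, outside probability $o(1)$, the full trajectories of two surviving walkers stay at distance more than $1$ from each other.

*In the bulk.* Let $f(x)$ be the quenched probability that the diffusion from $x$ first hits $\Pi_h$ in $\{y\le y_*\}$, conditioned on reaching $\Pi_h$ before $\{x_1=\frac14\}$. This is a ratio of positive harmonic functions. Hence $f(x')\ge c_0f(x)$ whenever $|x-x'|\le1$ and $x_1,x_1'\in[2,h-2]$.

By the strong Markov property, the probability that the first walker visits $\{f\le1/2\}$ and survives is at most twice the probability that it ends in $\{y>y_*\}$. This is $o(1)$. Similarly, the second walker visits $\{f\ge c_0/2\}$ and survives with probability $o(1)$. This excludes close approaches in the bulk.

*Near the top.* From any point with $h-3\le x_1<h$, the diffusion reaches $\Pi_h$ within lateral distance $1$ with probability at least $c$. So, outside probability $o(1)$, the parts of the two trajectories in this layer lie in $\{y\le y_*-\sigma/16\}$ and $\{y\ge y_*+\sigma/16\}$ respectively.

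*Near the bottom.* By (F1), the part of a walker's entire trajectory in $\{x_1\le3\}$ is almost surely bounded. It therefore lies within $o(\sigma)$ of the starting point, in probability. This proves the claim.

Now tile space by cubes of diameter $1/10$. Fix the two collections of cubes visited by the trajectories. If these collections are at distance more than $R$, the two quenched laws restricted to this event are independent. Sum over such collections. On the resulting event, the annealed law of the surviving pair equals its law in two independent environments.

The total masses of these two laws both tend to $p^2$, by (P4). By the claim, their total variation distance therefore tends to zero. This contradicts Lemma 1(d). ∎

Let $T(h)$ be the least $T$ with the following property. From any two points of $\Pi_0$, with probability at least $\pi/2$, two walkers are both alive with gap at least $\sigma(h)$ at some level $a\le T$.

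**Proposition 5.** *There is $C$ such that $T(h)\le Ch$ for all $h$.*

*Proof.* The trial principle and the definition of $\pi$ give the following fact.

> (3) If, from every starting pair, the gap $\sigma(h)$ is reached within $H$ levels with probability at least $\varepsilon$, then $T(h)\le CH/\varepsilon$.

Hence $T$ is finite, by (P3). It is also nondecreasing. It suffices to find an integer $n\ge2$ and a constant $C'$ such that
$$T(nh)\le\max\{C'h,\ nT(h)\}\quad\text{for all large }h,$$
since $T(n^j)/n^j$ is then bounded.

Fix a large $n$, and suppose this fails. Then along a sequence $h\to\infty$,
$$T(nh)/h\to\infty,\qquad T(nh)>nT(h). \tag{4}$$
Write $\sigma=\sigma(h)$ and $u=m_h/h$. In this proof $c$ and $C$ do not depend on $n$, whereas $O(\cdot)$ and $o(\cdot)$ may. By (3) and (4), we have:

> (5) Along no subsequence can walkers reach the gap $\sigma(nh)$ from every starting pair, within $O(h)$ levels, with probability bounded below.

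By Lemma 3, the same holds with routes of $O(1)$ moves in place of walkers. To contradict (5), we need only consider initial gaps smaller than $\sigma(nh)$.

*Step 1. We have $\sigma(nh)\le C\sqrt n\,\sigma$. For fixed $i$, the maximum of $|Y_a-ua|/\sigma$ over the levels $a\le ih$ at which a walker is alive is tight.*

By (2) and Doob's inequality, a route of $N$ plain moves of height $h$ satisfies $E|\gamma|_u^2\le CN\sigma^2$. Take $N=\Lambda^3n$. If $\sigma(nh)>C\sqrt n\,\sigma$ with $C$ large, this route has $|\gamma|_u\le\sigma(nh)$ with probability at least $1-\eta_0/2$.

By (1) and Lemma 1(c), there is a level $a\le Nh$ at which a walker has $|Y_a-ua|>4\sigma(nh)$ with probability at least $\eta_0$. The walker and the route together contradict (5).

The same comparison proves tightness. The deviation of the route is $O(\sigma)$ in probability, and we now know that $\sigma(nh)=O(\sigma)$.

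*Step 2. For fixed $i$, two walkers from the same point satisfy $Y_{ih}-Y_{ih}'=o(\sigma)$ in probability on joint survival.*

Step 1 and Lemma 1(a) give $\sigma(ih)=O(\sigma)$ and $|v_{ih}-u|\,ih=O(\sigma)$. Thus $|\gamma|_{v_{ih}}/\sigma(ih)$ is tight on survival.

If the assertion failed, the first inequality in (2) would give $s(ih)\ge\varepsilon>0$ along a subsequence. By the law of large numbers, a route of right moves and a route of left moves would then separate by $\sigma(nh)$ within $O(1)$ moves. This contradicts (5).

*Step 3. From any initial gap at least $\sigma$, walkers reach the gap $\sigma(nh)$ within $O(h)$ levels with probability at least $c/\sqrt n$.*

Orient the gap so that it is initially positive. The difference of the displacements of two plain moves has mean zero and exponential tails on the scale $\sigma$. It is therefore at least $-\sigma/4$ with probability at least $c$. By Lemma 3, with probability at least $c$ both walkers are alive at level $h$ with signed gap at least $3\sigma/4$. Condition on this event.

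At each level $ih$ with $i\ge1$, attach to each living walker an auxiliary plain move of height $h$ from its current position. Call the displacements $\xi_{i+1}$ and $\xi'_{i+1}$. By (P4), a death after level $h$ has probability $o(1)$. Moreover,
$$Y_{(i+1)h}-Y_{ih}=\xi_{i+1}+o(\sigma)\quad\text{in probability}, \tag{6}$$
and likewise for the other walker. To prove (6), take a further walker from the same initial point. By Step 2 and Lemma 3, both the actual endpoint and the auxiliary endpoint are within $o(\sigma)$ of its endpoint when it survives. Its quenched survival probability is at least a positive random variable with a fixed law, so (6) follows.

Let $x_1$ be the signed gap at level $h$ divided by $\sigma$, and set
$$x_{i+1}=x_i+(\xi'_{i+1}-\xi_{i+1})/\sigma .$$
By (P1) this is a martingale, whose increments have uniform exponential tails.

Let $A=C\sqrt n\ge\sigma(nh)/\sigma$ and $N=\lceil A^4\rceil$. There is nothing to prove when $x_1\ge A+1$, so consider $x_1<A+1$. Say that an *error* occurs at time $i$ if a walker is dead at level $ih$, or if the actual signed gap there differs from $\sigma x_i$ by more than $\sigma/8$. Let $\tau$ be the first $i$ at which $x_i\notin(5/8,A+1)$, or $i=N$, or an error occurs. By (6), errors have probability $o(1)$.

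Before $\tau$ the actual gap is at least $\sigma/2$. Lemma 4, together with Step 2 for one block, then shows that the conditional variance of the next increment is at least $c$.

The largest of the first $N$ increments exceeds $t$ in absolute value with probability at most $CNe^{-ct}$. For large $n$ this gives
$$Ex_\tau^2\le9A^2,\qquad E[x_\tau;\,x_\tau>2A]\le1/16 .$$
The variance bound gives $E\tau\le CA^2$, so $P(\tau=N)\le C/A^2$. Optional stopping gives
$$\tfrac34\le\tfrac58+2A\,P(x_\tau>\tfrac58)+\tfrac1{16}.$$
So the walkers reach the gap $A\sigma$ with probability at least $1/(32A)-C/A^2-o(1)$. This proves Step 3.

*Conclusion.* From any starting pair, the gap $\sigma$ is reached within $T(h)$ levels with probability at least $\pi/2$. Restart at the first such level and apply Step 3. By (3),
$$T(nh)\le C\sqrt n\,(T(h)+O(h)).$$
For large $n$ this contradicts (4). ∎

## 5. Narrow tubes

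**Proposition 6.** *For every $\varepsilon>0$ and integer $D\ge1$ there is $G$ with the following property. For all large $H$ there is a slope $u$ such that*
$$\mathbb P\Big(K_0^{DH}\big(|\gamma|_u\le\varepsilon\sigma(H)\big)\ge1/G\Big)\ge1-\varepsilon .$$

*Proof.* We first find an integer $\lambda\ge\Lambda$ and $s_0>0$ such that, for all large $h$,
$$\sigma(\lambda h)\ge\lambda^2\sigma(h)\qquad\text{or}\qquad s(\lambda h)\ge s_0. \tag{7}$$

By Proposition 5, two walkers from $0$ reach the gap $\sigma(h)$ at a first level $\tau\le Ch$ with probability at least $\pi/2$. Choose $\lambda$ large. By Lemma 1(b), with probability at least $\pi/4$ they do so while staying within $8\sigma(\lambda h)$ of the line of slope $v_{\lambda h}$.

Suppose that $\sigma(\lambda h)<\lambda^2\sigma(h)$. Continue both walkers from level $\tau$ by plain moves of height $\lambda h$, cut off at level $\lambda h$. The change in the signed gap has conditional mean zero and exponential tails on the scale $\sigma(h)$. So with probability at least $c$, all of the following hold:

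- the final gap is at least $\sigma(h)/2$;
- both paths have $|\gamma|_{v_{\lambda h}}\le C\sigma(\lambda h)$;
- both normalizing constants $W$ are at least $c$.

By (P2) and (2), two walkers have the first two properties with probability at least $c$. The first inequality in (2) now gives $s(\lambda h)\ge s_0$. This proves (7).

Given $H$, let $\lambda^m\le H<\lambda^{m+1}$ and $H_j=\lambda^{m-j}$. Then $\sigma(H_j)\le2^{-j}\sigma(H)$, and $N_j=D\lambda^{j+1}$ moves of height $H_j$ cover $DH$ levels. Fix a large $J$.

*Case 1: $s(H_j)\ge s_0$ for some $j\in[J,3J]$.* Put $h=H_j$ and $u=m_h/h$. Build a route from moves of height $h$, and let $S_i=(Y_{ih}-uih)/\sigma(h)$. Use a left move when $S_i\ge0$ and a right move otherwise.

The increments have uniform exponential tails and drift at least $s_0$ towards zero. Thus, for a small constant $\theta>0$,
$$Ee^{\theta|S_{i+1}|}\le Ee^{\theta|S_i|}+C .$$
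Together with (2), this gives $P(|\gamma|_u>j^2\sigma(h))\le CN_j^2e^{-cj^2}$. Both this bound and $j^22^{-j}$ are small when $J$ is large.

*Case 2: otherwise.* By (7), $\sigma(H_{3J})\le\lambda^{-4J}\sigma(H)$. Use $N_{3J}$ plain moves of height $H_{3J}$, with $u=v_{H_{3J}}$. Then
$$E|\gamma|_u\le CN_{3J}\,\sigma(H_{3J})\le CD\lambda^{1-J}\sigma(H).$$

In both cases, for $J$ large, a route of at most $N_{3J}$ moves stays in the required tube with probability at least $1-\varepsilon/4$. Lemma 3 with error $\varepsilon/4$, followed by Markov's inequality, completes the proof. ∎

## 6. Little mass is lost at large scales

Let $\mu_a$ be the endpoint marginal of $K_0^a$. Its mass $Z_a=q_a(0)$ is nonincreasing in $a$. For an integer $k\ge2$, define
$$\Phi_a(r)=\big(\mu_a^{\otimes k}\{\text{$k$-tuples with all gaps at least }r\}\big)^{1/k}.$$
This is $\mathcal F_a$-measurable, and (P2) and (P3) give
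$$Z_{a+1}\ge\kappa Z_a,\qquad \Phi_{a+1}(r-2)\ge\kappa\,\Phi_a(r). \tag{8}$$
Put $h_j=\Lambda^j$ and $\sigma_j=\sigma(h_j)$, so that $\sigma_{j+1}\ge2\sigma_j$.

Call level $a$ **$j$-rich** if $\Phi_a(50\sigma_j)\ge c_kZ_a$, where $c_k>0$ is the constant in the next lemma.

**Lemma 7.** *Let $\tau$ be a finite stopping level. The following statements hold conditionally on $\mathcal F_\tau$, for all $j$ that are large in terms of $k$ and the other parameters.*

*(i) With probability at least $c_k$, some level in $(\tau,\tau+k\Lambda^9h_j]$ is $j$-rich.*

*(ii) For all $D$ and $\eta>0$ there is $G=G(k,D,\eta)$ such that, with probability at least $1-\eta$,*
$$\Phi_a(49\sigma_j)\ge\Phi_\tau(50\sigma_j)/G\qquad(\tau\le a\le\tau+Dh_j).$$

*(iii) There are $b$, independent of $k$, and $D_k$ such that, with probability at least $1-e^{-k}$,*
$$\Phi_a(32\sigma_j)\ge e^{-b}\,\Phi_\tau(48\sigma_j)\qquad(\tau\le a\le\tau+h_j/D_k).$$

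*(iv) There are $c_*,t_0>0$, independent of $k$, such that for $t\ge t_0$, with probability at least $1-e^{-c_*kt}$,*
$$q(0)\ge e^{-t}\,\Phi_\tau(\sigma_j).$$

*Proof.* (i) Put $h=h_{j+9}$ and $\vartheta=(\eta_0/2)^k$. Take $u$ and $G$ from Proposition 6, with $H=h$, $D=k$ and $\varepsilon=\min(1/8,\vartheta/(2k))$. By (1) there are $a\le h$ and a sign, say positive, such that $P(Y_a-ua>\sigma(h)/2)\ge\eta_0/2$.

Sample $z_0$ from $\mu_\tau/Z_\tau$. Make $k$ successive restarts of length $a$, with endpoints $z_1,\dots,z_k$. With probability at least $\vartheta-k\varepsilon\ge\vartheta/2$, every restart has $Y_a-ua>\sigma(h)/2$ and the tube from every $z_i$ has quenched mass at least $1/G$. On this event, attach to each $z_i$ an independent walker constrained to its tube, and run it to level $\tau'=\tau+ka$.

The resulting endpoints have all gaps at least $\sigma(h)/4$. Their quenched sub-probability law $\nu$ has expected mass at least $\vartheta G^{-k}/2$. By (P2), each marginal of $\nu$ is at most $\mu_{\tau'}/Z_\tau$.

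Given fewer than $k$ points, some coordinate of each such tuple has gap at least $\sigma(h)/8$ from all of them. So the set of points with that property has $\mu_{\tau'}$-mass at least $Z_\tau|\nu|/k$. Choosing $k$ points successively gives
$$\Phi_{\tau'}(\sigma(h)/8)\ge Z_\tau|\nu|/k .$$
Since $|\nu|\le1$ and $\sigma(h)/8\ge50\sigma_j$, assertion (i) follows for a small $c_k$.

For the remaining parts, restrict $\mu_\tau^{\otimes k}$ to the relevant separated tuples. If each tuple is bad with conditional probability at most $\eta/2$, then with probability at least $1-\eta$ at least half of this mass lies on good tuples.

(ii) Use Proposition 6 with $H=h_j$ and $\varepsilon=\min(1/2,\eta/(2k))$. Call a tuple good if all $k$ of its tubes have the mass given by that proposition. Following these tubes changes each gap by at most $\sigma_j$.

(iv) By Lemma 2, $\mathbb Eq(0)^{-\alpha/2}<\infty$. Markov's inequality and (P4) give constants $c_*,t_0$, independent of $k$, such that for $t\ge t_0$ and sufficiently separated points,
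$$\mathbb P\Big(\prod_{i\le k}q(z^i)<(4e^{-t})^k\Big)\le\tfrac14e^{-c_*kt}. \tag{9}$$
By (P2), $q(0)^k\ge\int\prod_iq(z^i)\,d\mu_\tau^{\otimes k}$. This proves (iv).

(iii) Let $h'=\lfloor h_j/D_k\rfloor$ and $w(z)=K_z^{h'}(|\gamma|_{v_{h_j}}\le8\sigma_j)$. By Lemma 1(b), $\mathbb E[q_{h'}(z)-w(z)]\le C/D_k$. Recall that $q_{h'}\ge q>0$. We can therefore choose $D_k$ so that, for each tuple, $w(z^i)\ge q(z^i)/2$ for all $i$ outside probability $e^{-k}/4$.

Now use (9) with $t=b:=\max(t_0,1/c_*)$. Paths counted by $w$ change each gap by at most $16\sigma_j$. ∎

**Proposition 8.** *For all $\varepsilon\in(0,1)$ and $M$, and all large integers $L$,*
$$\mathbb P\big(q_L(0)<L^{-\varepsilon}q_{\lfloor L^\varepsilon\rfloor}(0)\big)\le L^{-M}.$$

*Proof.* We first show that a substantial part of the mass stays spread out at every level. We then use Lemma 7(iv) to bound the loss of total mass.

*Choice of constants.* They are chosen in the following order.

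1. Put $b'=b+\log(1/\kappa)$. Choose $\delta>0$ at most $\min\{1/10,\ \varepsilon/(4b'),\ \varepsilon/(4\log\Lambda)\}$, and put $\theta=(M+3)/\delta$.
2. Choose $k$ with $2e^{\theta-k}\le1$ and $c_*k\varepsilon/4\ge M+1$.
3. By repeated use of Lemma 7(i), choose $J$ so that an $(i-J)$-rich level appears within $h_i/D_k$ levels with probability at least $1-e^{-k}$, for all large $i$.
4. Put $\eta=e^{-\theta J}/2$. In the same way, choose $D$ so that $[\tau+h_j,\tau+Dh_j]$ contains a $(j+1)$-rich level with probability at least $1-\eta$.
5. Take $G=G(k,D,\eta)$ from Lemma 7(ii).

Let $j_0=\lfloor\frac\varepsilon2\log_\Lambda L\rfloor$, and let $\tau_0$ be the first $j_0$-rich level. By Lemma 7(i),
$$\mathbb P(\tau_0>L^\varepsilon)\le\exp(-cL^{\varepsilon/2}), \tag{10}$$
where $c$ depends on $k$.

*Cycles.* Starting from $\tau_0$ with index $j_0$, we perform successive cycles. A cycle with index $j$ starts at a $j$-rich level $\tau$ and begins with an **ascent**.

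- The ascent succeeds on reaching a $(j+1)$-rich level $a\ge\tau+h_j$. A new cycle then starts there, with index $j+1$.
- The ascent fails if, without having succeeded, it reaches level $\tau+Dh_j$ or a level where the inequality of Lemma 7(ii) is violated.

An ascent fails with conditional probability at most $2\eta$. At a failure level $a$, (8) gives
$$\Phi_a(48\sigma_j)\ge\kappa c_kZ_\tau/G .$$

After a failed ascent we start a **repair** with index $i=j$. Consider a repair with index $i$ that starts at level $\tau'$.

- It succeeds on reaching a later $(i-J)$-rich level. A new cycle then starts there, with index $i-J$.
- It fails if, without having succeeded, it reaches level $\tau'+\lfloor h_i/D_k\rfloor$ or a level where the inequality of Lemma 7(iii), with $(\tau',i)$ in place of $(\tau,j)$, is violated. A new repair then starts there, with index $i-1$.

A repair fails with conditional probability at most $2e^{-k}$. Since $48\sigma_{i-1}\le32\sigma_i-2$, at a failure level $a$ the bound (8) gives
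$$\Phi_a(48\sigma_{i-1})\ge e^{-b'}\,\Phi_{\tau'}(48\sigma_i).$$

Counting failures up to level $a$, define
$$\Delta(a)=J\cdot\#\{\text{failed ascents}\}+\#\{\text{failed repairs}\}.$$
Halt the procedure at level $L$, or as soon as $\Delta>\delta\log L$. All indices used are at least $j_*=\lfloor j_0/3\rfloor$, so Lemma 7 applies when $L$ is large.

Let $\tau(a)\le a$ be the start of the cycle containing level $a$, and put $G_1=Ge^b/(\kappa c_k)$. The preceding inequalities show that, at every level up to halting,
$$\Phi_a(\sigma_{j_*})\ge G_1^{-1}Z_{\tau(a)}\,e^{-b'(\Delta(a)-\Delta(\tau(a)))}. \tag{11}$$

*Failures are few.* At the start of each cycle, the index equals $j_0+\#\{\text{successful ascents}\}-\Delta$. An ascent with $h_j\ge L$ cannot succeed before level $L$. Hence at most $\log_2L+3\delta\log L+5\le2\log_2L$ ascents and repairs are started.

Each of them multiplies $e^{\theta\Delta}$ by a factor with conditional mean at most $2$, because $2\eta e^{\theta J}\le1$ and $2e^{\theta-k}\le1$. Therefore
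$$\mathbb P(\Delta>\delta\log L\text{ at halting})\le L^{2-\theta\delta}=L^{-M-1}. \tag{12}$$

*The loss of mass.* Put $U_a=-\log Z_a-b'\Delta(a)$. By (8), $U$ increases by at most $\log(1/\kappa)$ per level. Fix $t>\max\{t_0,\log(G_1/\kappa)\}$. Let $\zeta_l$ be the first level, from $\tau_0$ up to halting, at which $U_a\ge U_{\tau_0}+2lt$. Put $\zeta_l=\infty$ if there is none.

On $\{\zeta_l<\infty\}$, (11) gives
$$-\log\Phi_{\zeta_l}(\sigma_{j_*})<U_{\tau_0}+(2l+1)t+b'\Delta(\zeta_l).$$
Apply Lemma 7(iv) at $\zeta_l$. Since $Z_a\ge q(0)$ and $\Delta$ is nondecreasing, we get $\zeta_{l+1}=\infty$ with conditional probability at least $1-e^{-c_*kt}$. Taking $l=\lceil\varepsilon\log L/(4t)\rceil$,
$$\mathbb P(\zeta_l<\infty)\le e^{-c_*ktl}\le L^{-M-1}. \tag{13}$$

Outside the events in (10), (12) and (13),
$$\log(Z_{\tau_0}/Z_L)\le2lt+b'\delta\log L\le\varepsilon\log L,$$
and $Z_{\tau_0}\ge Z_{\lfloor L^\varepsilon\rfloor}$. ∎

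## 7. Proof of Theorem A

### 7.1 Polynomial lateral confinement

Write $X=(X^1,\bar X)$. Let $\mathcal D(H)$ be the maximum of $|\bar X|$ before the diffusion leaves $\{|x_1|<H\}$.

**Lemma 9.** *There is $C_*$ such that $P_0(\mathcal D(H)>tH^{C_*})\le2^{-t}$ for all $H\ge2$ and $t\ge1$.*

*Proof.* By (F1), there is $c_0\in(0,1)$ such that the event
$$\mathcal E=\Big\{X_t^1\to\infty,\ \text{ and for all }t:\ X^1_t>-\tfrac14,\ \ 1+X_t^1\ge c_0\big(1+\max_{s\le t}X_s^1\big)\Big\}$$
has probability $p_0>0$. For a large constant $A\ge4$, we prove by induction on $j\ge1$ that
$$P_0(\mathcal D(2^j)>tA^j)\le p_02^{-t-1}\qquad(t\ge1). \tag{14}$$
This implies the lemma. For $j=1$ it holds because $\mathcal D(2)$ has an exponential tail, by the support theorem.

Assume (14) up to $j$. With probability at least $p_0/2$, the event $\mathcal E$ occurs and
$$\mathcal D(2^i)\le(j-i+1)A^i\le2^i(A/2)^j\qquad\text{for all }i\le j.$$
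The diffusion then reaches level $2^j$ inside the cone $\{|\bar x|\le\beta(1+x_1)\}$, where $\beta=2c_0^{-1}(A/2)^j$. Call this event, or a translate of it, a *climb*.

Fix a lateral coordinate and a sign, and put $\phi(x)=x_1\pm x_i/\beta$. During a climb, the change in $\phi$ stays in $[-1,2^{j+1}+1]$. Let $S_l$ be the first time that $\phi(X)=l2^{j+5}$.

Suppose $S_l$ occurs before the exit from $\{|x_1|<2^{j+1}\}$. Let $f(x)$ be the quenched probability, from $x$, of entering $\{x_1\ge2^{j+1}\}$ before $\phi$ reaches $(l+1)2^{j+5}$. When $\phi(x)\le(l+1)2^{j+5}-10$, we have $f(x)\ge cf(x+2e_1)$. This follows from Harnack's inequality, or from the support theorem if $x$ is near the target level.

Starting from $X_{S_l}$, alternate this inequality with a climb, at most four times. This reaches the target level. Each climb uses coefficients at distance more than $R$ from the half-space $\{\phi\le l2^{j+5}\}$ and from the earlier climbs. Hence the conditional probability of leaving the slab before $S_{l+1}$ is at least a constant $c>0$ that does not depend on $j$ or $A$.

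Summing over coordinates and signs, and using $\beta2^j=2c_0^{-1}A^j$, we obtain
$$P_0(\mathcal D(2^{j+1})>r)\le Ce^{-cr/A^j}.$$
For large $A$, this gives (14) for $j+1$. ∎

### 7.2 Every long path offers an escape

Let $L$ be a large integer, and let $B_0$ be the box in (F3) with $\tilde L=L^{3/2}$. Put $C_0=2\sqrt d+10$. Call $x$ an **exit point** if, with quenched probability at least $L^{-1/4}$, the diffusion from $x$ reaches level $L+2$ before entering
$$\{x':\ x_1'\le x_1+1,\ |x'-x|\ge C_0\}.$$

**Lemma 10.** *For every $M$ and all large $L$, the following holds outside $\mathbb P$-probability $L^{-M}$. There is a closed set of exit points that meets every continuous path in $\overline{B_0}$ of diameter at least $L^{1/10}$.*

*Proof.* Fix a small $\varepsilon>0$. Put $m=\lfloor(3L)^\varepsilon\rfloor$ and $r=(m+1)^{C_*+2}$. For $z\in\mathbb Z^d$, let $q'(z)$ be the part of $q_m(z)$ carried by trajectories that stay within distance $r$ of $z$. Lemma 9 gives $\mathbb E[q_m(z)-q'(z)]\le2^{-m}$. Since $q_m\ge q$, Lemma 2 gives
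$$\mathbb P(q'(z)<L^{-1/8})\le CL^{-\alpha/8}.$$

Tile space by closed cubes of side $r$. Call a cube *bad* if $q'(z)<L^{-1/8}$ for some $z\in\mathbb Z^d$ within distance $C_0$ of it. For $\varepsilon$ small, we have $r\le L^{1/30}$, and a cube is bad with probability at most $L^{-\alpha/16}$. These events have a bounded range of dependence when distance is measured in cubes.

A path of diameter $L^{1/10}$ meets a chain of $\lceil L^{1/20}\rceil$ distinct adjacent cubes. Counting such chains shows that, outside probability $\exp(-L^{1/20})$, every such path in $\overline{B_0}$ meets a cube that is not bad.

By Proposition 8 and a union bound, we may also assume that $q_{3L}(z)\ge(3L)^{-\varepsilon}q_m(z)$ for every $z\in\mathbb Z^d$ within distance $C_0$ of $B_0$.

Let $x\in\overline{B_0}$ lie in a cube that is not bad. Choose $z\in\mathbb Z^d$ with $z_1\ge x_1+1$ and $|z-x|\le C_0/2-1$. Then $q_{3L}(z)\ge L^{-1/5}$.

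Consider the probability in the definition of an exit point, with the forbidden set fixed, as a function of the starting point. It is at least $q_{3L}(z)$ at $z+e_1/2$. This remains true if the target level $L+2$ is replaced by $z_1+3L$, and the function is then harmonic in the ball of radius $C_0$ about $x$. By Harnack's inequality, its value at $x$ is at least $cL^{-1/5}\ge L^{-1/4}$. So $x$ is an exit point. ∎

Fix an environment as in Lemma 10. We bound the two ways of leaving $B_0$ other than through its front face.

*The back face.* To reach it, the diffusion must cross at least $L^{4/5}$ horizontal layers of thickness $L^{1/10}$, separated from each other by the same distance. It visits the closed set of exit points in each layer. After the first such visit in a layer, it reaches the next layer before leaving $B_0$ with probability at most $1-L^{-1/4}$. So this exit has probability at most $\exp(-L^{1/2})$.

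*A side face.* Use instead $cL^{7/5}$ separated strips of width $L^{1/10}$ parallel to that face. Consider the first visit to the closed set of exit points in each strip. If the diffusion leaves through this face, then one of the $O(L)$ slabs $\{a\le x_1\le a+1\}$ contains at least $L^{1/3}$ of these visits. After one such visit, another occurs in the same slab before the exit with probability at most $1-L^{-1/4}$. So this exit has probability at most $CL\exp(-L^{1/12})$.

Now let $B$ be the box in (F3) with $\tilde L=L^{13/5}$. Since $p_B\ge p_{B_0}$, we have proved that for every $M$ and all large $L$,
$$\mathbb E(1-p_B)\le\mathbb E(1-p_{B_0})\le L^{-M}. \tag{15}$$

### 7.3 The effective criterion

It remains to bound the lower tail of $p_B$. By (15), a walker advances $L+2$ levels, with its whole trajectory within lateral distance $\sqrt d\,L^{3/2}$ of its starting point, with probability at least $p/2$.

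Repeat the proof of Lemma 2, imposing this constraint on each restart. There are at most $L+2$ rounds, since each advances at least one level. All trajectories used therefore stay within lateral distance $CL^{5/2}$ of the origin, far from the sides of $B$. In that region, (P2) and (P3) remain valid for the diffusion killed on those sides, after decreasing the Harnack constant if necessary. We obtain
$$\mathbb P(p_B<e^{-t})\le Ce^{-ct},$$
uniformly in large $L$.

For a small fixed $s\in(0,1/2]$, the Cauchy–Schwarz and Jensen inequalities give
$$\mathbb E\rho_B^s\le\big(\mathbb E(1-p_B)\big)^s\big(\mathbb Ep_B^{-2s}\big)^{1/2}\le CL^{-sM}.$$
Since $M$ is arbitrary, (F3) applies for large $L$. This proves Theorem A. ∎

## 8. Proof of Theorem C

By [ZM] for $d=2$ and [O1] for $d\ge3$, we have $P_0(A_\ell)=1$. By [O3], there is a deterministic velocity $v$ with $v\cdot\ell>0$. After a signed permutation of the coordinates, $v\cdot e_1>0$. We use these results only to reduce to the coordinate direction $e_1$ and to obtain the lattice form of (F1).

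Sections 2–7 then apply with the following changes.

- A walker from $z$ is the walk started at $z$ and killed when it steps below level $z_1$.
- $\mathcal F_a$ is generated by the transition probabilities at sites with $x_1<a$. Then (P1) follows from independence, and (P2) from the Markov property.
- (P3) uses one lateral step followed by one step in direction $e_1$.
- Harnack's inequality and the support theorem were used only over bounded distances. Both are replaced by uniform ellipticity.
- In Lemma 4, two disjoint paths have the same annealed weight in a common environment as in independent environments.
- In Section 7, continuous paths are replaced by nearest-neighbour paths, and hitting times of hyperplanes by crossing times.

This verifies the lattice form of (F3), namely [Sz2, Theorem 2.4], whose boxes have first coordinate in $(-L+2,L+2)$. Hence $(T')|e_1$ holds. By [GR], $(T')|e_1$ implies $(T)|e_1$. By [Sz1, Theorem 1.1], $(T)$ then holds in every direction having positive scalar product with $v$, and in particular in direction $\ell$. ∎
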